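\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rng}{\operatorname{rng}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\lh}{\operatorname{lg}}
\newcommand{\Bad}{\operatorname{Bad}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\mc}{\operatorname{mc}}
\newcommand{\fin}{{\rm fin}}
\newcommand{\rest}{{\restriction}}
\newcommand{\cat}{{}^\frown}
\newcommand{\C}{{\mathbb C}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\F}{{\cal F}}
\newcommand{\K}{{\cal K}}
\newcommand{\QED}{\hfill$\blacksquare$\medskip}
\newcommand{\Proof}{\noindent{\sc Proof}\hspace{0.2in}}
\newcommand{\Why}{\noindent{\em Why?}\ \ }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}{Claim}[theorem]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
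\newtheorem{thema}[theorem]{Thema}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conclusion}[theorem]{Conclusion}

\title{A positive partition relation for $\aleph_\omega^{\aleph_0}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{section}{-1}
\maketitle

\begin{abstract}
We settle Problem 20.1 of Erd\H{o}s, Hajnal, M\'at\'e and Rado, which asks
whether $\aleph_\omega^{\aleph_0}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$
can be proved without GCH. It cannot:
\begin{quotation}
\noindent if {\em GCH holds and there is a strong cardinal},

\noindent then {\em in some generic extension GCH holds below $\aleph_\omega$,
$\aleph_\omega^{\aleph_0}=\aleph_{\omega+6}$ and
$\aleph_\omega^{\aleph_0}\rightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2$.}
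\end{quotation}
The same model allows any number of colours below $\aleph_\omega$, and finite
cliques of any size in place of triangles. Neither range can be enlarged.
\end{abstract}

\section{Introduction}

\begin{notation}
\begin{enumerate}
\item In a forcing notion $q\leq p$ means that $q$ is the stronger condition.
It is $\lambda$-closed if decreasing sequences of length $<\lambda$ have lower
bounds.
\item The length of a sequence $s$ is $\lh(s)$. For distinct
$\xi,\zeta\in{}^\kappa2$, $\xi\wedge\zeta$ is their longest common initial
segment.
\item If $f$ is a partial function on $\Lambda$ and
$\iota:\Lambda'\to\Lambda$, then $f\circ\iota$ is the partial function on
$\Lambda'$ with domain $\iota^{-1}[\dom(f)]$.
\end{enumerate}
\end{notation}

\begin{definition}
\begin{enumerate}
\item $\lambda\rightarrow(\chi,(\sigma)_\theta)^2$ means that every
$c:[\lambda]^2\to1+\theta$ has a homogeneous set of size $\chi$ in colour $0$,
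or a homogeneous set of size $\sigma$ in some non-zero colour.
\item In $\lambda\rightarrow(\chi,(\fin)_\theta)^2$ the second alternative
becomes: some non-zero colour has homogeneous sets of every finite size.
\end{enumerate}
\end{definition}

\begin{thema}
Let $\lambda$ be singular. A graph is the union of $\cf(\lambda)$
triangle-free graphs and has no independent set of size $\lambda^+$. How many
vertices can it have?
\end{thema}

By the Erd\H{o}s--Rado theorem it has at most $\lambda^{\cf(\lambda)}$
vertices. Erd\H{o}s, Hajnal and Rado showed that the bound is attained when
$2^\lambda=\lambda^+$ (\cite{EHR}; see \cite[\S20]{EHMR}). If we forbid
infinite cliques in place of triangles, then for $\lambda=\aleph_\omega$ it is
attained in ZFC (see \ref{sharp}). This leaves the following question.

\begin{problem}[{\cite[Problem 20.1]{EHMR}}]
\label{problem}
Can
\[\aleph_\omega^{\aleph_0}\nrightarrow(\aleph_{\omega+1},(3)_{\aleph_0})^2\]
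be proved without assuming GCH?
\end{problem}

The relation is trivial when $2^{\aleph_0}>\aleph_\omega$. Garti, Hayut and
Shelah \cite{GHS} record the problem as open, together with its weaker form on
$\aleph_{\omega+1}$ vertices \cite[Problem 5]{EH}. They show that the weaker
form is consistent with $\aleph_\omega$ being a strong limit and
$2^{\aleph_\omega}>\aleph_{\omega+1}$. That form is not our subject, and our
theorem does not decide it. For \ref{problem} we obtain a positive relation
(see \ref{main} and \ref{final}):
\begin{quotation}
\noindent If {\em GCH holds, there is a strong cardinal and $6\leq N<\omega$},

\noindent then {\em in some generic extension GCH holds below $\aleph_\omega$,
$\aleph_\omega^{\aleph_0}=2^{\aleph_\omega}=\aleph_{\omega+N}$, and}
\[\aleph_\omega^{\aleph_0}\rightarrow(\aleph_{\omega+1},(\fin)_\theta)^2
\quad\mbox{\em for every }\theta<\aleph_\omega.\]
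\end{quotation}

\begin{remark}
{\em
A related scheme appears in Shelah's work on cellularity of free products
\cite[\S\S2--4]{Sh575}. There the vertices are branches of a tree of height
$\cf(\lambda)$, and the relation between two branches is read from a local
structure at a single level. Tuples of branches are analysed by iterated
quantifiers over complete ideals. An edge appears in every large set because
the branches are {\em cofinal}: no large set of them stays locally small at all
levels. The negative relations of \cite{GHS} have the same form.

Our argument runs in the opposite direction. In our model the non-zero colours
of an {\em arbitrary} colouring are contained, on a suitable set, in local
relations between branches. Iterated filter quantifiers show that these
relations have no large cliques (Section 3). We then find $\aleph_{\omega+1}$
branches that stay locally independent at every level (Section 4).

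The forcing is the extender-based Prikry forcing with collapses of Gitik and
Magidor \cite{GM} (see also \cite{Gi}). We write it in the style of Merimovich
\cite{Me}, with a guiding generic as in Woodin's constructions. Sections 1 and
2 are therefore not new, but we give proofs for the version we use. The
cleaning in \ref{clean} is a double $\Delta$-system argument of the kind found
in \cite{To} and \cite{Sh289}. The perfect tree in \ref{main} is modelled on
Galvin's proof of his theorem on open partitions of pairs of reals. The one
partition theorem we quote is the Erd\H{o}s--Rado relation
$\beth_3(\lambda)^+\rightarrow(\lambda^+)^4_\lambda$ for infinite $\lambda$.
}
\end{remark}

\section{Preliminaries: filters on steps}

\begin{hypothesis}
\label{hyp}
Throughout Sections 1--4:
\begin{description}
\item[(a)] GCH holds in $V$, $6\leq N<\omega$ and $\mu=\kappa^{+N}$;
\item[(b)] $j:V\to M$ is elementary with critical point $\kappa$,
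${}^\kappa M\subseteq M$ and $H(\mu)\subseteq M$.
\end{description}
\end{hypothesis}

A strong cardinal $\kappa$ carries such an embedding. Note that $M$ computes
$\kappa^{+N}$ and $H(\kappa^{+N})$ correctly. We put $\Omega=H(\mu)$, a set of
size $\mu$, and write $C(\rho,\rho')$ for the Levy collapse
$\Col(\rho^{+(N+1)},{<}\rho')$.

\begin{definition}
\begin{enumerate}
\item A {\em stem} is a sequence
$t=\langle(\rho_0,p_0),\ldots,(\rho_m,p_m)\rangle$ such that $\rho_0=\omega$,
$\rho_1<\ldots<\rho_m<\kappa$ are inaccessible, and
$p_i\in C(\rho_i,\rho_{i+1})$, where $\rho_{m+1}$ stands for $\kappa$. We write
$t'\leq t$ if $t',t$ have the same $\rho_i$'s and $p'_i\supseteq p_i$ for all
$i$.
\item An {\em object} on a set $d$ is a partial function from $d$ to $V_\kappa$
of size $<\kappa$. A {\em history} on $d$ is a finite sequence of objects on
$d$.
\item A {\em step} on $d$ is a triple $x=(\rho_x,p_x,\nu_x)$, where
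$\rho_x<\kappa$ is inaccessible, $p_x\in C(\rho_x,\kappa)$ and $\nu_x$ is an
object on $d$. The operations $x\rest d'$ and $x\circ\iota$ (for injective
$\iota$) act on $\nu_x$. We let $t\cat x=t\cat\langle(\rho_x,p_x)\rangle$; this
is a stem if and only if $t\in V_{\rho_x}$.
\item A set of steps is {\em open} if it is closed under strengthening $p_x$.
\item For an object $\nu$, $\nu\prec x$ means that $|\nu|<\rho_x$,
$\rng(\nu)\subseteq V_{\rho_x}$ and $\dom(\nu)\subseteq\dom(\nu_x)$. For a
history $h$, $h\prec x$ means that this holds for every term of $h$.
\end{enumerate}
\end{definition}

There are $\kappa$ stems. On a set of size $\leq\kappa$ there are at most
$\kappa$ objects, histories and steps.

\begin{proposition}
\label{guide}
There is a family $\K$ of functions $F$, defined on the inaccessibles
$\rho<\kappa$ and with $F(\rho)\in C(\rho,\kappa)$, such that:
\begin{description}
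\item[(a)] for every $\K'\in[\K]^{\leq\kappa}$ some $F\in\K$ satisfies
$j(F)(\kappa)\supseteq j(F')(\kappa)$ for all $F'\in\K'$;
\item[(b)] if $D_\rho\subseteq C(\rho,\kappa)$ is dense open for each $\rho$,
then some $F\in\K$ has $F(\rho)\in D_\rho$ for all $\rho$.
\end{description}
\end{proposition}

\Proof List the sequences in (b) in order type $\kappa^+$. We choose $F_i$ for
$i<\kappa^+$ so that $j(F_i)(\kappa)$ is $\subseteq$-increasing. At a stage
$i>0$ write $i=\{i_\gamma:\gamma<\kappa\}$. Let
$F(\rho)=\bigcup_{\gamma<\rho}F_{i_\gamma}(\rho)$ when this is a condition, and
$F(\rho)=\emptyset$ otherwise. Then $j(F)(\kappa)$ is the union of the earlier
$j(F_{i'})(\kappa)$. At stage $0$ let $F$ be constantly $\emptyset$. Obtain
$F_i$ by extending each $F(\rho)$ into the $i$-th dense set. \QED

\begin{definition}
Let $|d|\leq\kappa$ and let $\tau$ be a function into $\Omega$ with
$d\subseteq\dom(\tau)$. Put
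\[\mc_\tau(d)=\{(j(a),\tau(a)):a\in d\}\in M.\]
\begin{enumerate}
\item $E_\tau(d)$ is the ultrafilter on pairs $(\rho,\nu)$, with $\rho<\kappa$
inaccessible and $\nu$ an object on $d$, given by
\[Y\in E_\tau(d)\iff(\kappa,\mc_\tau(d))\in j(Y).\]
\item $\F_\tau(d)$ is the filter on the steps on $d$ generated by the sets
\[[Y,F]=\{(\rho,p,\nu):(\rho,\nu)\in Y,\ p\supseteq F(\rho)\}
\qquad(Y\in E_\tau(d),\ F\in\K).\]
\end{enumerate}
We omit $\tau$ when it is the identity of $\Omega$.
\end{definition}

\begin{proposition}
\label{filter}
Let $d,\tau$ be as above.
\begin{enumerate}
\item The sets $[Y,F]$ are open and form a base of $\F_\tau(d)$, which is
proper and $\kappa$-complete. For $y\in V_\kappa$ and a history $h$ on $d$, it
contains $\{x:y\in V_{\rho_x},\ h\prec x\}$.
\item If $\iota:d'\to d$ is injective, then $Y\in E_{\tau\circ\iota}(d')$ if
and only if $\{(\rho,\nu):(\rho,\nu\circ\iota)\in Y\}\in E_\tau(d)$. Hence for
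$X\in\F_{\tau\circ\iota}(d')$ the {\em pull-back} $\{x:x\circ\iota\in X\}$ is
in $\F_\tau(d)$.
\item If $X_{y,h}\in\F_\tau(d)$ for all $y\in V_\kappa$ and all histories $h$
on $d$, then $\F_\tau(d)$ contains the {\em diagonal intersection}
\[\{x:\ x\in X_{y,h}\mbox{ whenever }y\in V_{\rho_x}\mbox{ and }h\prec x\}.\]
\item If $X$ is an open set of steps on $d$, then $X$ or its complement is in
$\F_\tau(d)$.
\end{enumerate}
\end{proposition}

\Proof The relation $h\prec x$ does not involve $p_x$. In $M$, the histories
that are $\prec(\kappa,\mc_\tau(d))$ are exactly the $j(h)$ for histories $h$
on $d$. Together with \ref{guide}(a) this gives (1). Clause (2) holds because
$\mc_\tau(d)\circ j(\iota)=\mc_{\tau\circ\iota}(d')$.

(3) Let $[Y_{y,h},F_{y,h}]\subseteq X_{y,h}$, and take $F$ for the $\kappa$
functions $F_{y,h}$ by \ref{guide}(a). Let $Y$ consist of the $(\rho,\nu)$ such
that $(\rho,\nu)\in Y_{y,h}$ and $F(\rho)\supseteq F_{y,h}(\rho)$ whenever
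$y\in V_\rho$ and $h\prec(\rho,\nu)$. By the description of histories above,
$Y\in E_\tau(d)$. The set $[Y,F]$ is contained in the diagonal intersection.

(4) Write $d=\{a_\gamma:\gamma<\kappa\}$ (the case $d=\emptyset$ is the same
but simpler). The set $Y_0$ of $(\rho,\nu)$ with
$\dom(\nu)=\{a_\gamma:\gamma<\rho\}$ and $\rng(\nu)\subseteq H(\rho^{+N})$ is
in $E_\tau(d)$. For each $\rho$ there are at most $\rho^{+N}$ such $\nu$, and
$C(\rho,\kappa)$ is $\rho^{+(N+1)}$-closed. So the following set $D_\rho$ is
dense open: $p\in D_\rho$ if, for each such $\nu$, either $(\rho,p,\nu)\in X$
or no $p'\supseteq p$ has $(\rho,p',\nu)\in X$. Take $F$ by \ref{guide}(b) and
let $Y=\{(\rho,\nu)\in Y_0:(\rho,F(\rho),\nu)\in X\}$. Then $[Y,F]\subseteq X$
and $[Y_0\setminus Y,F]\cap X=\emptyset$. One of $Y$, $Y_0\setminus Y$ is in
$E_\tau(d)$. \QED

\begin{definition}
\begin{enumerate}
\item $\C(\Lambda)$ is the set of partial functions $f$ from $\Lambda$ to
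${}^{<\omega}V_\kappa$ with $|\dom(f)|\leq\kappa$, ordered by extension. It is
$\kappa^+$-closed and satisfies the $\kappa^{++}$-cc.
\item For an object $\nu$, the function $f^\nu$ has the same domain as $f$. It
sends $a$ to $f(a)\cat\langle\nu(a)\rangle$ if $a\in\dom(\nu)$, and to $f(a)$
otherwise. For a history $h$ we get $f^h$ by applying the terms of $h$ in turn.
\end{enumerate}
\end{definition}

Thus $f^h$ depends only on the part of $h$ that lives on $\dom(f)$, and
$f\subseteq f'$ implies $f^h\subseteq(f')^h$. If $h$ is a history on $\dom(f)$,
then every extension of $f^h$ is $(f')^h$ for some $f'\supseteq f$.

\begin{proposition}
\label{complete}
Let ${\cal D}$ be a family of at most $\kappa$ dense open subsets of
$\C(\Lambda)$. Then the set of $f$ such that $f^h\in D$ for every
$D\in{\cal D}$ and every history $h$ is dense open.
\end{proposition}

\Proof It is clearly open. Given $f_0$, build an increasing continuous sequence
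$\langle f_\gamma:\gamma\leq\kappa\rangle$ so that $f_{\gamma+1}^h\in D$ for
all $D\in{\cal D}$ and all histories $h$ on $\dom(f_\gamma)$. Each stage has at
most $\kappa$ tasks, so this is possible by the preceding remark and
$\kappa^+$-closure. Every history on $\dom(f_\kappa)$ is a history on some
$\dom(f_\gamma)$ with $\gamma<\kappa$. Hence $f_\kappa$ is as required. \QED

For an open $O\subseteq\C(\Lambda)$ we say that $f$ {\em settles} $O$ if either
$f\in O$ or no extension of $f$ is in $O$. The conditions settling $O$ form a
dense open set.

\section{Generic branches}

\begin{definition}
\label{forcing}
A condition in $\p$ is a triple $(t,f,A)$, where $t$ is a stem,
$f\in\C(\Omega)$, and $A\in\F(\dom(f))$ is open. We put
$(t',f',A')\leq(t,f,A)$ if there are $t^*\leq t$, $m\geq0$ and
$x_1,\ldots,x_m\in A$ such that, with
$h=\langle\nu_{x_1},\ldots,\nu_{x_m}\rangle$:
\begin{description}
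\item[(a)] $\nu_{x_i}\prec x_{i'}$ whenever $i<i'$;
\item[(b)] $t'=t^*\cat x_1\cat\cdots\cat x_m$ and $f'\supseteq f^h$;
\item[(c)] every $x\in A'$ satisfies $x\rest\dom(f)\in A$ and
$h\prec x\rest\dom(f)$.
\end{description}
We call this an {\em $m$-step extension}.
\end{definition}

The order is transitive: concatenate the two lists of steps, using (c) and the
openness of $A$. The steps are determined by the two conditions. Indeed, $t'$
gives $\rho_{x_i}$ and $p_{x_i}$. For $a\in\dom(f)$ the set
$\{i:a\in\dom(\nu_{x_i})\}$ is a final segment by (a), so $f'(a)$ and $f(a)$
give the values $\nu_{x_i}(a)$.

\begin{proposition}
\label{basic}
\begin{enumerate}
\item Finitely many conditions with the same stem and pairwise compatible
second coordinates have a common extension with that stem. In particular $\p$
satisfies the $\kappa^{++}$-cc.
\item For a statement $\varphi$ of the forcing language let
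\[O_t(\varphi)=\{f\in\C(\Omega):(t,f,A)\Vdash\varphi\mbox{ for some }A\}.\]
Then $O_t(\varphi)$ is open, and $t'\leq t$ implies
$O_t(\varphi)\subseteq O_{t'}(\varphi)$.
\end{enumerate}
\end{proposition}

\Proof Take unions of the second coordinates and intersect the pull-backs of
the third. \QED

\begin{lemma}
\label{prikry}
Every condition has a $0$-step extension that decides a given statement
$\varphi$.
\end{lemma}

\Proof Let $(t_0,f_0,A_0)$ be given. By \ref{complete} choose $f\supseteq f_0$
such that every $f^h$ settles all the sets $O_t(\varphi)$ and
$O_t(\neg\varphi)$. For each stem $t$ and history $h$ on $\dom(f)$ choose an
open $A_{t,h}\in\F(\dom(f))$ such that, for both
$\psi\in\{\varphi,\neg\varphi\}$:
\begin{description}
\item[(i)] if $f^h\in O_t(\psi)$, then $(t,f^h,A_{t,h})\Vdash\psi$;
\item[(ii)] the statement ``$t\in V_{\rho_x}$ and
$(f^h)^{\nu_x}\in O_{t\cat x}(\psi)$'' has the same truth value for all
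$x\in A_{t,h}$.
\end{description}
For (ii) use \ref{filter}(4). Let $A\in\F(\dom(f))$ be open and contained in
both the diagonal intersection of the $A_{t,h}$ and the pull-back of $A_0$.

Take an extension of $(t_0,f,A)$ deciding $\varphi$ with the least possible
number $m$ of steps. Say that it forces $\psi$, and suppose that $m>0$. Let $x$
be its last step, $t\cat x$ its stem, and $h$ the history of the earlier steps.
By the choice of $f$ we have $(f^h)^{\nu_x}\in O_{t\cat x}(\psi)$. Since
$x\in A_{t,h}$, the statement in (ii) is true throughout $A_{t,h}$.

Consider the $(m-1)$-step extension $\pi=(t,f^h,\{x\in A:h\prec x\})$. Let
$\pi'$ extend $\pi$ by at least one step, the first being $x'$, and put
$h'=h\cat\langle\nu_{x'}\rangle$. Then $x'\in A_{t,h}$, so
$(t\cat x',f^{h'},A_{t\cat x',h'})\Vdash\psi$ by (i). The later steps of $\pi'$
are in $A_{t\cat x',h'}$ by the choice of $A$. So $\pi'$ extends this condition
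once its third coordinate is shrunk. Such $\pi'$ are dense below $\pi$, hence
$\pi\Vdash\psi$. This contradicts the minimality of $m$. \QED

\begin{conclusion}
\label{arith}
$\p$ preserves all cardinals $\geq\kappa$. It forces that
$\kappa=\aleph_\omega$, that GCH holds below $\kappa$, and that
$\kappa^{\aleph_0}=2^\kappa=\mu=\aleph_{\omega+N}$.
\end{conclusion}

\Proof The generic sequence $\langle\rho_m:m<\omega\rangle$ is cofinal in
$\kappa$. Let $\dot a$ name a subset of some $\theta<\kappa$, and take a
condition whose stem ends with $\rho_m>\theta$, where $m\geq1$. Call
$\langle p_i:i<m\rangle$ its lower part. It belongs to
$Q=\prod_{i<m}C(\rho_i,\rho_{i+1})$, and $|Q|=\rho_m$. The $0$-step extensions
that keep the lower part form a $\rho_m^+$-closed order.

Run through the pairs $(\gamma,q)\in\theta\times Q$. Whenever the current
condition has a $0$-step extension with lower part $q$ deciding
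``$\gamma\in\dot a$'', adopt the rest of that extension and keep the original
lower part. By \ref{prikry}, for every $\gamma$ the $q$ that decide
``$\gamma\in\dot a$'' together with the final upper part are dense below the
original lower part. So $\dot a$ is forced into the extension by $Q$.

Thus every bounded subset of $\kappa$ is added by a finite product of these
Levy collapses. It follows that the infinite cardinals below $\kappa$ are the
$\rho_i^{+r}$ with $r\leq N+1$, that $\kappa=\aleph_\omega$, and that GCH holds
below $\kappa$.

If $\kappa^+$ were collapsed, it would get a cofinality $\theta<\kappa$. Let
$\dot g$ name a function from $\theta$ to $\kappa^+$. By \ref{complete} extend
a given condition to some $(t_0,f,A)$ such that every $f^h$ settles all the
open sets
\[\{f':(t,f',A')\mbox{ decides }\dot g(\gamma)\mbox{ for some }A'\}.\]
Suppose that an extension with stem $t$ and history $h$ decides
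$\dot g(\gamma)$. Then so does some $(t,f^h,A')$, and by \ref{basic}(1) the
value depends only on $(t,h,\gamma)$. There are $\kappa$ such triples, so
$\dot g$ is forced to be bounded. Larger cardinals are preserved by the chain
condition.

For $a\in[\kappa,\mu)$ let $\eta_a\in{}^\omega V_\kappa$ be the union of the
$f(a)$ over the generic filter. If $a\neq a'$, then almost all steps $x$ have
$\nu_x(a)\neq\nu_x(a')$, with both values ordinals $\geq\rho_x$. Hence by
density the branches $\eta_a$ are distinct, and $\kappa^{\aleph_0}\geq\mu$.
Finally $|\p|=\mu=\mu^{\kappa^+}$, so $2^\kappa\leq\mu$ by counting nice names.
\QED

\section{Getting clique-free local relations}

\begin{hypothesis}
\label{name}
In this section:
\begin{description}
\item[(a)] $\Theta$ is a set of fewer than $\kappa$ non-zero colours, and
$2\leq k(n)<\omega$ for $n\in\Theta$;
\item[(b)] $\dot c$ is a $\p$-name for a function from $[\mu]^2$ to
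$\{0\}\cup\Theta$;
\item[(c)] it is forced that no $n\in\Theta$ has a homogeneous set of size
$k(n)$;
\item[(d)] $\pi_0=(t_0,f_0,A_0)\in\p$.
\end{description}
For $\alpha<\beta<\mu$ we let
$O_{t,n}(\alpha,\beta)=O_t(\dot c(\alpha,\beta)=n)$.
\end{hypothesis}

The first task is to separate the coordinates that belong to a pair of vertices
from those that belong to a single vertex.

\begin{notation}
Suppose that $R\subseteq\Omega$ and that $v_\alpha:I\to\Omega$ are given for
$\alpha\in Z$. Let $\Lambda_k$ be the disjoint union of $R$ and $I\times k$. A
partial function on $\Lambda_k$ is written $(g;u_0,\ldots,u_{k-1})$, where $g$
is its part on $R$ and the $u_l$ are partial functions on $I$. For distinct
$\alpha_0,\ldots,\alpha_{k-1}\in Z$ let
\[\tau_{\alpha_0\ldots\alpha_{k-1}}=
({\rm id}_R;v_{\alpha_0},\ldots,v_{\alpha_{k-1}}):\Lambda_k\to\Omega.\]
\end{notation}

\begin{lemma}
\label{clean}
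There are $Z\in[\mu]^{\kappa^+}$, a set $R$ with
$\dom(f_0)\subseteq R\subseteq\Omega$, a non-empty set $I$, injections
$v_\alpha:I\to\Omega$ for $\alpha\in Z$, sets $D_{\alpha\beta}\subseteq\Omega$
for $\alpha<\beta$ in $Z$, and open sets $\Bad(t,n)\subseteq\C(\Lambda_2)$ such
that:
\begin{description}
\item[(a)] the sets $R$, $\rng(v_\alpha)$ and $D_{\alpha\beta}$ are pairwise
disjoint;
\item[(b)] for $d\in[\Lambda_2]^{\leq\kappa}$ and distinct $\alpha,\beta\in Z$,
the ultrafilter $E_{\tau_{\alpha\beta}}(d)$ depends only on $d$ and on whether
$\alpha<\beta$;
\item[(c)] $t'\leq t$ implies $\Bad(t,n)\subseteq\Bad(t',n)$;
\item[(d)] if $\alpha<\beta$ are in $Z$ and $f\in\Bad(t,n)$, then
$(f\circ\tau_{\alpha\beta}^{-1})\cup w\in O_{t,n}(\alpha,\beta)$ for some
$w\in\C(D_{\alpha\beta})$;
\item[(e)] if $\alpha<\beta$ are in $Z$ and $f\in O_{t,n}(\alpha,\beta)$, then
$f\circ\tau_{\alpha\beta}$ has an extension in $\Bad(t,n)$.
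\end{description}
\end{lemma}

\Proof For $\alpha<\beta<\mu$ choose a maximal antichain of each
$O_{t,n}(\alpha,\beta)$. These have size $\leq\kappa^+$. So there is an
injection $b_{\alpha\beta}:\kappa^+\to\Omega$ with $b_{\alpha\beta}(0)=\alpha$
whose range includes $\dom(f_0)$ and the domains of all members of these
antichains. Colour $\alpha_0<\alpha_1<\alpha_2<\alpha_3$ by the following data:
\begin{description}
\item[$(*)_1$] which equations
$b_{\alpha_l\alpha_m}(i)=b_{\alpha_{l'}\alpha_{m'}}(i')$ hold;
\item[$(*)_2$] for each $t,n$, the set
$O'_{t,n}=\{f\in\C(\kappa^+):f\circ b_{\alpha_0\alpha_1}^{-1}\in
O_{t,n}(\alpha_0,\alpha_1)\}$;
\item[$(*)_3$] the ultrafilters $E_\tau(d)$ for
$d\in[\kappa^+\times3]^{\leq\kappa}$, where
$\tau(i,l)=b_{\alpha_l\alpha_{l+1}}(i)$.
\end{description}
By GCH there are at most $\kappa^{++}$ colours, and
$\mu\geq\kappa^{+6}=\beth_3(\kappa^{++})^+$. So there is a homogeneous set
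$Z_0=\{z_\gamma:\gamma<\kappa^+\}$, listed increasingly. As $Z_0$ has no last
element, homogeneity applies to pairs and triples as well.

Call $i<\kappa^+$ {\em left-free} if
$b_{\alpha\beta}(i)=b_{\alpha'\beta}(i)$ for $\alpha<\alpha'<\beta$ in $Z_0$.
Call it {\em right-free} if $b_{\alpha\beta}(i)=b_{\alpha\beta'}(i)$ for
$\alpha<\beta<\beta'$ in $Z_0$. In both definitions ``some'' and ``all'' are
equivalent. The {\em base} of $(i,\alpha,\beta)$ is obtained from
$\{\alpha,\beta\}$ by removing $\alpha$ if $i$ is left-free and removing
$\beta$ if $i$ is right-free.

Let $Z'=\{z_{\gamma+1}:\gamma<\kappa^+\mbox{ a limit ordinal}\}$. For
$\alpha\in Z'$ let $\alpha_*$ and $\alpha^*$ be its predecessor and successor
in $Z_0$. Neither is in $Z'$.

\begin{claim}
If $\alpha<\beta$ and $\gamma<\delta$ are in $Z'$ and
$b_{\alpha\beta}(i)=b_{\gamma\delta}(i')$, then $(i,\alpha,\beta)$ and
$(i',\gamma,\delta)$ have the same base.
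\end{claim}

\Why Suppose that $\alpha$ is in the first base but not in the second; the
other cases are symmetric. If $\alpha$ is one of $\gamma,\delta$, then that
argument is free for $i'$. We may replace it by $\alpha_*$ without changing
$b_{\gamma\delta}(i')$. So assume $\alpha\notin\{\gamma,\delta\}$. Now
$(\alpha^*,\beta,\gamma,\delta)$ is ordered like
$(\alpha,\beta,\gamma,\delta)$. By $(*)_1$,
$b_{\alpha^*\beta}(i)=b_{\gamma\delta}(i')=b_{\alpha\beta}(i)$. Thus $i$ is
left-free, a contradiction.
\medskip

Let $Z=Z'\setminus\{\min Z'\}$. Split $\kappa^+$ into four parts: $J$ (free on
both sides), $J_0$ (only right-free), $J_1$ (only left-free) and $J_2$ (free on
neither side). Put $R=b_{\alpha\beta}[J]$, which does not depend on the pair,
and $D_{\alpha\beta}=b_{\alpha\beta}[J_2]$. Define
\[v_\alpha(i)=b_{\alpha\alpha^*}(i)\quad(i\in J_0),\qquad
v_\alpha(i)=b_{\alpha_*\alpha}(i)\quad(i\in J_1).\]
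By $(*)_1$, whether $v_\alpha(i)=v_\alpha(i')$ does not depend on $\alpha$. Let
$I$ be the quotient of $J_0\cup J_1$ by this equivalence, so that $v_\alpha$
becomes an injection on $I$. It is non-empty, since $0\in J_0$.

Members of $R$, $\rng(v_\alpha)$ and $D_{\alpha\beta}$ have bases $\emptyset$,
$\{\alpha\}$ and $\{\alpha,\beta\}$ respectively. So the claim gives (a). A
member of $\dom(f_0)$ lies in the range of every $b_{\alpha\beta}$, so its base
is empty and it is in $R$.

For $\alpha<\beta$ in $Z$, let $\tau$ be the map that $(*)_3$ attaches to
$(\alpha_*,\alpha,\beta,\beta^*)$. Both $\tau_{\alpha\beta}$ and
$\tau_{\beta\alpha}$ are compositions of $\tau$ with injections
$\Lambda_2\to\kappa^+\times3$ that do not depend on the pair. So (b) follows
from \ref{filter}(2).

There is also an injection $\iota:\kappa^+\setminus J_2\to\Lambda_2$,
independent of $\alpha<\beta$, such that
$\tau_{\alpha\beta}\circ\iota=b_{\alpha\beta}\rest(\kappa^+\setminus J_2)$. Let
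\[\Bad(t,n)=\{f\in\C(\Lambda_2):f\circ\iota\supseteq
f'\rest(\kappa^+\setminus J_2)\mbox{ for some }f'\in O'_{t,n}\}.\]
Clause (c) follows from \ref{basic}(2). For (d) take
$w=(f'\rest J_2)\circ b_{\alpha\beta}^{-1}$. For (e), $f$ is compatible with
some member $f_1$ of the chosen antichain, and
$(f\cup f_1)\circ\tau_{\alpha\beta}\in\Bad(t,n)$. \QED

Fix the objects given by \ref{clean}. Write $E^+(d)$ and $\F^+(d)$ for
$E_{\tau_{\alpha\beta}}(d)$ and $\F_{\tau_{\alpha\beta}}(d)$ when
$\alpha<\beta$. Write $E^-(d)$ and $\F^-(d)$ for them when $\alpha>\beta$. Both
signs are needed, because two branches may change their relative position from
one level to the next.

\begin{definition}
\begin{enumerate}
\item For a finite sequence $\sigma$ of signs we define
$\Bad(t,n,\sigma)\subseteq\C(\Lambda_2)$ by recursion on $\lh(\sigma)$. Let
$\Bad(t,n,\langle\rangle)=\Bad(t,n)$. Let
$f\in\Bad(t,n,\langle\varepsilon\rangle\cat\sigma)$ if
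\[\{x:t\in V_{\rho_x}\mbox{ and }f^{\nu_x}\in\Bad(t\cat x,n,\sigma)\}
\in\F^\varepsilon(\dom(f)).\]
\item $f$ is {\em $(t,n,\sigma)$-safe} if it has no extension in
$\Bad(t,n,\sigma)$.
\item $f\in\C(\Lambda_2)$ is {\em complete} if every $f^h$ settles every
$\Bad(t,n,\sigma)$.
\item $(g;u)\in\C(\Lambda_1)$ is {\em quiet} if for every history $h$ on
$\Lambda_1$, writing $(g;u)^h=(g';u')$, the condition $(g';u',u')$ is
$(t,n,\sigma)$-safe for all $t,n,\sigma$.
\end{enumerate}
\end{definition}

By induction on $\lh(\sigma)$ and \ref{filter}(1),(2), the set
$\Bad(t,n,\sigma)$ is open, and it grows when $t$ is strengthened. In
particular the set of steps displayed in (1) is open. By \ref{complete}, the
complete conditions form a dense open set.

\begin{lemma}
\label{noclique}
Let $n\in\Theta$ and $k=k(n)$. For no $t,\sigma$ is there
$(g;u_0,\ldots,u_{k-1})\in\C(\Lambda_k)$ such that
$(g;u_l,u_m)\in\Bad(t,n,\sigma)$ for all $l<m<k$.
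\end{lemma}

\Proof We argue by induction on $\lh(\sigma)$, for all $t$ at once. Suppose
that $f=(g;u_0,\ldots,u_{k-1})$ is a counterexample.

Let $\sigma=\langle\rangle$. Choose $\alpha_0<\ldots<\alpha_{k-1}$ in $Z$, and
for $l<m$ choose $w_{lm}\in\C(D_{\alpha_l\alpha_m})$ by \ref{clean}(d). By
\ref{clean}(a),
\[(f\circ\tau_{\alpha_0\ldots\alpha_{k-1}}^{-1})\cup\bigcup_{l<m}w_{lm}\]
is a member of $\C(\Omega)$. It lies in every $O_{t,n}(\alpha_l,\alpha_m)$. By
\ref{basic}(1) some condition forces $\{\alpha_l:l<k\}$ to be homogeneous in
colour $n$. This contradicts \ref{name}(c).

Let $\sigma=\langle\varepsilon\rangle\cat\sigma'$. Choose
$\alpha_0,\ldots,\alpha_{k-1}\in Z$, increasing if $\varepsilon=+$ and
decreasing if $\varepsilon=-$. Put $\tau=\tau_{\alpha_0\ldots\alpha_{k-1}}$.
For $l<m$, the set of steps witnessing $(g;u_l,u_m)\in\Bad(t,n,\sigma)$ pulls
back to a member of $\F_\tau(\dom(f))$. Take a step $x$ in all these
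pull-backs. Then $f^{\nu_x}$ is a counterexample for $t\cat x$ and $\sigma'$.
\QED

\begin{lemma}
\label{quiet}
The quiet conditions are dense in $\C(\Lambda_1)$.
\end{lemma}

\Proof By \ref{complete} it is enough to show, for fixed $t,n,\sigma$, that the
open set of $(g;u)$ for which $(g;u,u)$ is $(t,n,\sigma)$-safe is dense.
Suppose that no extension of $(g_0;u_0)$ belongs to it. For $l<k=k(n)$ choose
in turn
\[(g_{l+1};w_l,u_{l+1})\in\Bad(t,n,\sigma)\quad\mbox{extending}\quad
(g_l;u_l,u_l).\]
If $l<m<k$, then $w_m\supseteq u_m\supseteq u_{l+1}$. So
$(g_k;w_0,\ldots,w_{k-1})$ contradicts \ref{noclique}. \QED

\begin{lemma}
\label{step}
Assume that $f$ is complete and that $f^h$ is
$(t,n,\langle\varepsilon\rangle\cat\sigma)$-safe. Then
\[\{x:t\in V_{\rho_x}\mbox{ and }(f^h)^{\nu_x}\mbox{ is
$(t\cat x,n,\sigma)$-safe}\}\in\F^\varepsilon(\dom(f)).\]
\end{lemma}

\Proof The set $X$ of steps $x$ with $t\in V_{\rho_x}$ and
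$(f^h)^{\nu_x}\in\Bad(t\cat x,n,\sigma)$ is open. It is not in
$\F^\varepsilon(\dom(f))$, because
$f^h\notin\Bad(t,n,\langle\varepsilon\rangle\cat\sigma)$. By \ref{filter}(4)
its complement is in the filter. If $x\notin X$ and $t\in V_{\rho_x}$, then
$(f^h)^{\nu_x}$ is safe, since $f$ is complete. \QED

\section{The main result}

\begin{theorem}
\label{main}
{\em If} Hypothesis \ref{hyp} holds, {\em then} $\p$ forces
$\mu\rightarrow(\kappa^+,(\fin)_\theta)^2$ for every $\theta<\kappa$.
\end{theorem}

\Proof Suppose that $\pi_0=(t_0,f_0,A_0)$ forces $\dot c$ to be a
counterexample for $\theta$. Replace each non-zero colour $\gamma$ by the pair
$(\gamma,k)$, where $k\geq2$ is least such that $\gamma$ has no homogeneous set
of size $k$. Let $\dot c$ be constantly $0$ below conditions incompatible with
$\pi_0$. Then \ref{name} holds with $k(\gamma,k)=k$, so Section 3 applies. We
shall find an extension of $\pi_0$ forcing that there is a homogeneous set of
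size $\kappa^+$ in colour $0$.
\medskip

\noindent{\bf A tree of conditions.}\ \ By \ref{quiet} choose a quiet
$(g_0;u_{\langle\rangle})$ with $g_0\supseteq f_0$ and
$u_{\langle\rangle}\neq\emptyset$. List ${}^{<\kappa}2$ in order type $\kappa$,
with shorter sequences first. Along this list we increase $g_0$ and define
$u_s\in\C(I)$, taking unions at limits in both cases.

When $s$ is reached, let $g'$ be the current condition on $R$. Extend
$(g';u_s,u_s)$ to
$(g'';u_{s\cat\langle0\rangle},u_{s\cat\langle1\rangle})$ so that both this
condition and the one with its last two entries interchanged are complete. Then
continue with $g''$. Let $g$ be the final union. We have arranged that:
\begin{description}
\item[$(\odot)$] for $s\in{}^{<\kappa}2$ and $l<2$, the condition
$f_{s,l}=(g;u_{s\cat\langle l\rangle},u_{s\cat\langle1-l\rangle})$ is complete
and extends $(g_0;u_{\langle\rangle},u_{\langle\rangle})$.
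\end{description}
Put $d=\dom(g)$, $e=\bigcup_s\dom(u_s)$ and $d_2=d\cup(e\times2)$. These sets
have size $\leq\kappa$. For $\xi\in{}^\kappa2$ choose $u_\xi\in\C(I)$ with
domain $e$ extending all the $u_{\xi\rest\gamma}$.

Apply \ref{step} to each $f_{s,l}$ and pull the resulting sets back to $d_2$.
Intersect over $l,n,\sigma$, and take the diagonal intersection over $(s,t)$
and $h$. We obtain $Y^+\in E^+(d_2)$, $Y^-\in E^-(d_2)$ and, by \ref{guide}(a),
a single $F\in\K$ such that:
\begin{description}
\item[$(\otimes)$] {\em if} $x\in[Y^\varepsilon,F]$, $s,t\in V_{\rho_x}$,
$h\prec x$, $l<2$, $n\in\Theta$, and $f_{s,l}^h$ is
$(t,n,\langle\varepsilon\rangle\cat\sigma)$-safe,

{\em then} $(f_{s,l}^h)^{\nu_x}$ is $(t\cat x,n,\sigma)$-safe.
\end{description}

\noindent{\bf One coordinate that guides all the vertices.}\ \ Choose distinct
$\alpha_\xi\in Z$ for $\xi\in{}^\kappa2$, and let
$v_\xi=v_{\alpha_\xi}\rest e$. Write $e=\{i_\gamma:\gamma<\kappa\}$, with
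repetitions if necessary. Let $a^*$ be the function on ${}^\kappa2$ defined by
\[a^*(\xi)=\langle v_\xi(i_\gamma):\gamma<\kappa\rangle.\]
Since $2^\kappa<\mu$ and $\mu$ is regular, $a^*\in\Omega$. So $a^*$ is itself a
coordinate of the forcing. Put $d^*=d\cup\{a^*\}$. This set is disjoint from
each $v_\xi[e]$, because $d\subseteq R$ and $v_\xi[e]$ is contained in the
transitive closure of $a^*$.

For an object $\nu$ with $a^*\in\dom(\nu)$ and for $r\in{}^\rho2$ put, when
this makes sense,
\[w(\rho,\nu,r)=\{(i_\gamma,\nu(a^*)(r)(\gamma)):\gamma<\rho\}.\]
Let $Y^*$ be the set of $(\rho,\nu)$, with $\nu$ an object on $d^*$, such that:
\begin{description}
\item[$(\oplus)_1$] for each $r\in{}^\rho2$, $w(\rho,\nu,r)$ is defined and is
an object on $e$;
\item[$(\oplus)_2$] for distinct $r,r'\in{}^\rho2$,
\[\big(\rho,\ (\nu\rest d;\ w(\rho,\nu,r),\ w(\rho,\nu,r'))\big)
\in Y^+\cup Y^-.\]
\end{description}
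We check that $Y^*\in E(d^*)$. In $M$, for $\xi\in{}^\kappa2$,
\begin{equation}
\label{seed}
j(w)(\kappa,\mc(d^*),\xi)=\{(j(i),v_\xi(i)):i\in e\}.
\end{equation}
So for distinct $\xi,\zeta$ the pair that appears in $(\oplus)_2$ is
$(\kappa,\mc_{\tau_{\alpha_\xi\alpha_\zeta}}(d_2))$. By \ref{clean}(b) it is in
$j(Y^+)$ if $\alpha_\xi<\alpha_\zeta$, and in $j(Y^-)$ otherwise.

Extend $g$ to $g^*$ with domain $d^*$, and define
\[\pi^*=(t_0,g^*,A^*),\qquad A^*=\{x\in[Y^*,F]:x\rest\dom(f_0)\in A_0\}.\]
For $\xi\in{}^\kappa2$ let
$\pi_\xi=(t_0,\ g^*\cup(u_\xi\circ v_\xi^{-1}),\ A_\xi)$, where $A_\xi$ is the
set of all steps $x$ on $d^*\cup v_\xi[e]$ such that
\[x\rest d^*\in A^*\quad\mbox{and}\quad
\nu_x\circ v_\xi=w(\rho_x,\nu_x,\xi\rest\rho_x).\]
The set $A_\xi$ is open. It is in $\F(d^*\cup v_\xi[e])$ by (\ref{seed}), since
$j(\xi)\rest\kappa=\xi$. Thus $\pi_\xi\leq\pi^*\leq\pi_0$. Let $\dot X$ name
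the set of those $\alpha_\xi$ for which $\pi_\xi$ is in the generic filter.

\begin{claim}
$\pi^*\Vdash|\dot X|=\kappa^+$.
\end{claim}

\Why As $\kappa^+$ is preserved, it suffices to show that every
$\pi=(t,f,A)\leq\pi^*$ is compatible with $\pi_\xi$ for all but $\kappa$ many
$\xi$. The sets $v_\xi[e]$ are pairwise disjoint, so all but $\kappa$ many of
them miss $\dom(f)$. Fix such a $\xi$.

Let $x_1,\ldots,x_m\in A^*$ be the steps leading from $\pi^*$ to $\pi$. Enlarge
$\nu_{x_i}$ by $w(\rho_{x_i},\nu_{x_i},\xi\rest\rho_{x_i})\circ v_\xi^{-1}$.
The enlarged steps are in $A_\xi$. They still satisfy \ref{forcing}(a): the
added parts have increasing domains, the $i$-th has size $\leq\rho_{x_i}$, and
its values lie in the transitive closure of $\nu_{x_i}(a^*)$. Let $h$ be their
history and put $f'=f\cup(u_\xi\circ v_\xi^{-1})^h$. Let $A'$ be the
intersection of the pull-backs of $A$ and of $\{x\in A_\xi:h\prec x\}$. Then
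$(t,f',A')$ extends both $\pi$ and $\pi_\xi$.

\begin{claim}
$\pi^*\Vdash$ ``$\dot X$ is homogeneous in colour $0$''.
\end{claim}

\Why Otherwise there are $\xi,\zeta$ with $\alpha=\alpha_\xi<\beta=\alpha_\zeta$,
a colour $n\in\Theta$, and a condition $\pi=(t,f,A)\leq\pi_\xi,\pi_\zeta$ which
forces $\dot c(\alpha,\beta)=n$. Put $s=\xi\wedge\zeta$ and $l=\xi(\lh(s))$.

Consider the steps leading from $\pi_\xi$ to $\pi$ and those leading from
$\pi_\zeta$ to $\pi$. By the remark after \ref{forcing}, the two lists have the
same restrictions to $d^*$, say $(\rho_i,p_i,\nu_i)\in A^*$ for
$1\leq i\leq m$. (Here we number only the steps beyond $t_0$.) Define steps on
$d_2$ by
\[y_i=\big(\rho_i,\ p_i,\ (\nu_i\rest d;\ w(\rho_i,\nu_i,\xi\rest\rho_i),\
w(\rho_i,\nu_i,\zeta\rest\rho_i))\big).\]
For $0\leq i\leq m$ let $h_i=\langle\nu_{y_1},\ldots,\nu_{y_i}\rangle$, and let
$t^i$ be the stem $t$ with its last $m-i$ terms removed. For $i<m$ we then have
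\[t^i\in V_{\rho_{i+1}},\qquad t^{i+1}=t^i\cat y_{i+1},\qquad
h_i\prec y_{i+1}.\]
By the definitions of $A_\xi$ and $A_\zeta$,
\begin{equation}
\label{ext}
f\circ\tau_{\alpha\beta}\ \supseteq\ (g;u_\xi,u_\zeta)^{h_m}\ \supseteq\
f_{s,l}^{h_m}.
\end{equation}

Let $i^*$ be the number of $i\in[1,m]$ with $\rho_i\leq\lh(s)$. If
$1\leq i\leq i^*$, then $\xi\rest\rho_i=\zeta\rest\rho_i$, so the last two
entries of $\nu_{y_i}$ are equal. If $i>i^*$, then $s\in V_{\rho_i}$ and
$\xi\rest\rho_i\neq\zeta\rest\rho_i$. In this case $(\oplus)_2$ gives a sign
$\varepsilon_i$ with $y_i\in[Y^{\varepsilon_i},F]$. We prove by induction on
$i\in[i^*,m]$ that
\[f_{s,l}^{h_i}\ \mbox{ is }\
(t^i,n,\langle\varepsilon_{i+1},\ldots,\varepsilon_m\rangle)\mbox{-safe.}\]

For $i=i^*$, the history $h_{i^*}$ acts in the same way on the two copies of
$I$. So by $(\odot)$, $f_{s,l}^{h_{i^*}}$ extends $(g';u',u')$, where
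$(g';u')=(g_0;u_{\langle\rangle})^h$ for a history $h$ on $\Lambda_1$. As
$(g_0;u_{\langle\rangle})$ is quiet, $f_{s,l}^{h_{i^*}}$ is safe for every
choice of the three parameters. The passage from $i$ to $i+1$ is $(\otimes)$,
applied to $x=y_{i+1}$.

For $i=m$ we get that $f_{s,l}^{h_m}$ has no extension in $\Bad(t,n)$. But
$f\in O_{t,n}(\alpha,\beta)$, so $f\circ\tau_{\alpha\beta}$ has such an
extension by \ref{clean}(e). This contradicts (\ref{ext}).
\medskip

The two claims contradict the choice of $\pi_0$. \QED

\begin{conclusion}
\label{final}
Let $6\leq N<\omega$. If the existence of a strong cardinal is consistent, then
so is the conjunction of:
\begin{description}
\item[(a)] GCH holds below $\aleph_\omega$, and
$\aleph_\omega^{\aleph_0}=2^{\aleph_\omega}=\aleph_{\omega+N}$;
\item[(b)]
$\aleph_\omega^{\aleph_0}\rightarrow(\aleph_{\omega+1},(\fin)_\theta)^2$ for
every $\theta<\aleph_\omega$.
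\end{description}
In particular, relative to a strong cardinal, the relation in Problem
\ref{problem} is independent of ZFC.
\end{conclusion}

\Proof A strong cardinal is consistent with GCH, so \ref{arith} and \ref{main}
give (a) and (b). Under GCH the negative relation holds by \cite{EHR}. \QED

\section{The limits of the result}

Clause (b) of \ref{final} cannot be extended to infinite cliques or to
$\aleph_\omega$ colours. The examples are the classical ones of Sierpi\'nski
type.

\begin{proposition}
\label{sharp}
In ZFC:
\begin{enumerate}
\item
$\aleph_\omega^{\aleph_0}\nrightarrow(\aleph_{\omega+1},(\aleph_0)_{\aleph_0})^2$;
\item $\aleph_\omega^{\aleph_0}\nrightarrow(3)^2_{\aleph_\omega}$.
\end{enumerate}
\end{proposition}

\Proof Well-order ${}^\omega\aleph_\omega$. Suppose that $\eta$ precedes
$\eta'$ and that they first differ at $m$.

(1) Give the pair colour $m+1$ if $\eta(m)>\eta'(m)$, and colour $0$ otherwise.
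An infinite homogeneous set in colour $m+1$ would yield an infinite descending
sequence of ordinals. A homogeneous set in colour $0$ is a lexicographically
increasing sequence $\langle\eta_\gamma:\gamma<\delta\rangle$. For
$\gamma+1<\delta$, send $\gamma$ to the shortest initial segment of
$\eta_{\gamma+1}$ that is not an initial segment of $\eta_\gamma$. This map is
injective, so $|\delta|\leq\aleph_\omega$.

(2) Give the pair the colour $\{\eta\rest(m+1),\eta'\rest(m+1)\}$. Every colour
class is bipartite. \QED

\begin{remark}
{\em
\begin{enumerate}
\item If $\aleph_\omega$ is a strong limit and the positive relation holds,
then $2^{\aleph_\omega}>\aleph_{\omega+1}$ by \cite{EHR}. So SCH fails, and
some large cardinal assumption is necessary for \ref{final}.
\item The bound $N\geq6$ was used only to find the homogeneous set in
\ref{clean}.
\end{enumerate}
}
\end{remark}

\begin{problem}
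Is $\aleph_\omega^{\aleph_0}=\aleph_{\omega+2}\rightarrow
(\aleph_{\omega+1},(3)_{\aleph_0})^2$ consistent?
\end{problem}

\begin{problem}
Is $\lambda^{\cf(\lambda)}\rightarrow(\lambda^+,(3)_{\cf(\lambda)})^2$
consistent for a singular $\lambda$ of uncountable cofinality?
\end{problem}

\end{document}
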